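\documentclass[reqno,10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,esint,enumitem}
\usepackage[margin=2.8cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\St}{\mathbb{S}^2}
\newcommand{\M}{\mathcal{M}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Ss}{\mathcal{S}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\e}{\varepsilon}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\step}[1]{\par\smallskip\noindent\underline{#1}\ }

\title[Singularities of harmonic maps in composites]{Uniform bounds on the singular set of harmonic maps in periodic and random composites}
\author{Claude}
\date{Autonomous unpublished manuscript}

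\begin{document}

\begin{abstract}
We study maps into a closed manifold which minimize a Dirichlet energy with rapidly oscillating coefficients, in any dimension $n\ge3$. For smooth periodic coefficients we prove that the sharp estimates of Naber and Valtorta hold with constants independent of the period: the gradient is bounded in weak $L^3$, and the singular set has bounded $(n-3)$-dimensional Minkowski content. For measurable coefficients, periodic or random, the same estimates hold above the homogenization length. The main tool is an almost-monotonicity formula with summable errors. It is obtained by adding correctors to a deformed average of the minimizer and projecting back onto the target. As an application, we bound the number of Bloch points in ground states of composite chiral ferromagnets.
\end{abstract}
\maketitle

\section{Introduction}

The state of a ferromagnet or of a liquid crystal is a map with values in a closed manifold, and equilibrium states need not be continuous. In micromagnetics the discontinuities are called Bloch points. They are defects through which skyrmions are created and destroyed, and one would like to know how many of them a ground state can contain. The leading term of the energy is the exchange term. For a composite with microstructure of size $\e$ it reads
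\begin{equation}\label{eq:energy}
\int a\Big(\frac x\e\Big)\nabla u:\nabla u\,dx,\qquad u\colon B_2\subset\R^n\to\M,
\end{equation}
where $n\ge3$, the matrix field $a$ is symmetric and uniformly elliptic, and $\M\subset\R^d$ is a smooth closed manifold.

For a homogeneous material the size of the singular set is well understood. Schoen and Uhlenbeck \cite{SU} showed that $\Sing(u)$ has dimension at most $n-3$, Cheeger and Naber \cite{CN} that $\nabla u\in L^p_{\rm loc}$ for $p<3$, and Naber and Valtorta \cite{NV} that
\begin{equation}\label{eq:NV}
\big|B_r(\Sing(u)\cap B_1)\big|\le Cr^3,\qquad \big|\{x\in B_1:|\nabla u(x)|>1/r\}\big|\le Cr^3\qquad(0<r\le1).
\end{equation}
See \cite{Li} for a recent introduction. The map $x\mapsto(x_1,x_2,x_3)/|(x_1,x_2,x_3)|$ shows that the exponent is optimal. All these results rest on the monotonicity formula, which is derived by deforming the domain. For \eqref{eq:energy} that derivation produces a relative error $r/\e$ on a ball of radius $r$, so it gives nothing above the scale $\e$. This leaves the following problem:
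\begin{center}
\emph{Do minimizers of \eqref{eq:energy} satisfy \eqref{eq:NV} with a constant independent of $\e$?}
\end{center}

The goal of this paper is to answer this question in the affirmative, for all dimensions and all closed targets. We make three contributions. First, we prove an almost-monotonicity formula for \eqref{eq:energy} whose errors are summable over dyadic scales. Second, we deduce \eqref{eq:NV} above the homogenization length for measurable coefficients, and at all scales for smooth periodic ones. Third, we apply the result to the full micromagnetic energy.

Let us first recall what is known. The $\Gamma$-limit of manifold-constrained energies was computed in \cite{BM,ADF,DDF} for periodic media and by Davoli, D'Elia and Ingmanns \cite{DDI} for stationary ergodic ones; see also \cite{ABMN}. Such results carry no information on scales that shrink with $\e$. For bounded measurable coefficients the singular set is $\mathcal H^{n-2}$-null \cite{Shi}, and for simply connected targets the gradient is integrable to some power slightly above $2$ \cite{HL,HKL}. The work closest to ours is that of Lin and Yan \cite{LY}, who carried the compactness method of Avellaneda and Lin \cite{AL} over to minimizing maps in periodic media and obtained uniform estimates in regions of small energy. We are not aware of an earlier uniform bound of the order \eqref{eq:NV} for general targets, nor of any such bound in random media. For linear equations, by contrast, there is a complete large-scale regularity theory \cite{AL,AS,AKM,GNO}, with recent advances in \cite{AKL,BFJR}. The analogous question on critical sets of solutions was treated by Lin and Shen \cite{LS}.

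Our first result concerns periodic media. Below, $u_\e$ is any minimizer of \eqref{eq:energy} for its own boundary values, with $\int_{B_2}|\nabla u_\e|^2\le\Lambda$.

\begin{thm}\label{thm:per}
If $a$ is smooth and periodic, then $u_\e$ satisfies \eqref{eq:NV} for every $\e\in(0,1]$, with $C=C(n,\M,a,\Lambda)$. In particular $\mathcal H^{n-3}(\Sing(u_\e)\cap B_1)\le C$, and $u_\e$ is bounded in $W^{1,p}(B_1)$ for every $p<3$.
\end{thm}

In a random medium there are rare regions in which homogenization sets in late, and a logarithm appears in the smallest admissible scale.

\begin{thm}\label{thm:ran}
Let $a$ be stationary with finite range of dependence. There are deterministic constants $P,C,C_p$ for which the following holds almost surely.
\begin{enumerate}[label=\rm(\alph*)]
\item For all small $\e$ we have $|B_r(\Sing(u_\e)\cap B_1)|\le Cr^3$ whenever $\e|\log\e|^P\le r\le1$.
\item Suppose that $a$ is smooth, with deterministic bounds on its derivatives, and that $\M$ is simply connected. Then for each $p<3$ and all small $\e$ we have $\int_{B_1}|\nabla u_\e|^p\le C_p$.
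\end{enumerate}
\end{thm}

Both statements follow from a deterministic result, Theorem \ref{thm:main}, which allows measurable coefficients and lower-order terms. The application to Bloch points is Theorem \ref{thm:bloch}.

Our starting point is the construction used for the upper bound in \cite{DDI}. There, a corrector with a smooth amplitude is added to a manifold-valued map, and the sum is projected back onto the manifold. The map itself need only be in $H^1$, and the constraint does not change the effective matrix. We turn this construction into a substitute for domain variations. Given a minimizer, we remove its microstructure by averaging and projecting, deform the domain, and then restore the microstructure as in \cite{DDI}. Minimality shows that the averaged gradient is almost stationary for the homogenized energy, with an error that is a power of $\e/r$.

The difficulty is that the average cannot be projected near the singularities, so we must know that little energy is stored there. This requires energy bounds at smaller scales, which is what monotonicity is meant to provide. We break the circle by an induction over scales. The last step is the covering scheme of \cite{NV}, arranged as in \cite{NV2,DMSV}. We give it in full, since our maps satisfy no exact monotonicity formula.

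The paper is organized as follows. Section \ref{sec:setting} contains the assumptions and the main estimate. In Section \ref{sec:prelim} we collect the corrector estimates and prove small-energy and compactness results. Section \ref{sec:mono} is devoted to almost-monotonicity, and Section \ref{sec:proof} to the proof of the main estimate. The applications are in Section \ref{sec:appl}.

\section{Setting and statement of the main estimate}\label{sec:setting}

\noindent\textbf{Notation.} We write $B_r(S)$ for the $r$-neighborhood of a set $S$, and $(f)_B$ for the mean of $f$ on $B$. A number is \emph{dyadic} if it is a power of $2$. The set $\Sing(u)$ is the complement of the largest open set on which $u$ is continuous. We put $a\nabla u:\nabla u=\sum_{i,j}a_{ij}\partial_iu\cdot\partial_ju$ and $\E(u;B)=\int_Ba\nabla u:\nabla u$. The nearest point projection $\pi$ onto $\M$ is smooth near $\M$, and there
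\begin{equation}\label{eq:proj}
|D\pi(y)\xi|\le(1+C\dist(y,\M))|\xi|.
\end{equation}
With $\psi(t)=(1-t)_+^4$ we define two normalized energies,
\[
\Theta(x,r)=r^{2-n}\int_{B_r(x)}|\nabla u|^2,\qquad
\theta(x,r)=r^{2-n}\int\psi\Big(\frac{|z-x|^2}{r^2}\Big)a\nabla u:\nabla u\,dz .
\]
Thus $\theta(x,r)\le C\Theta(x,r)$ and $\Theta(x,r/2)\le C\theta(x,r)$. We write $\Theta_v,\theta_v$ for the same quantities for a map $v$ and $a=\Id$. Constants $c,C>0$ depend on $n,\M$, the parameters $\lambda,\alpha$ below, and the energy bound under discussion.

\subsection{Assumptions}
Fix $\lambda,\alpha\in(0,1]$. For $\ell>0$ and $\kappa\ge0$ we call $(a,u)$ an \emph{$(\ell,\kappa)$-pair} if the following conditions hold.
\begin{enumerate}[label=(H\arabic*)]
\item The field $a$ is measurable and symmetric on $B_4$, with $\lambda\Id\le a\le\lambda^{-1}\Id$.
\item There are functions $\phi_i$ and skew-symmetric matrix fields $\sigma_i$ in $H^1(B_4)$ such that $a(e_i+\nabla\phi_i)=e_i+\dv\sigma_i$ for $i=1,\dots,n$. For every ball $B\subset B_4$ of radius $r\ge\ell$,
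\begin{equation}\label{eq:H2}
\fint_B|(\phi,\sigma)-(\phi,\sigma)_B|^2\le r^2(\ell/r)^{2\alpha}.
\end{equation}
\item We have $u\in H^1(B_4;\M)$. For every ball $B\subset B_4$ of radius $r$ and every $w\in H^1(B;\M)$ with the same trace as $u$,
\[
\E(u;B)\le\E(w;B)+\kappa r^{n-2+\alpha}.
\]
\end{enumerate}
Condition (H2) says that $a$ homogenizes to $\Id$ above the length $\ell$. A general effective matrix is reduced to $\Id$ by a linear change of variables. The constant $\kappa$ accounts for lower-order terms.

The conditions become weaker as $\ell$ and $\kappa$ increase, and we call a $(\delta,\delta)$-pair a \emph{$\delta$-pair}. If $B_{4r}(x)\subset B_4$, then the \emph{rescaling at $(x,r)$}, namely $(a(x+r\,\cdot),u(x+r\,\cdot))$, is an $(\ell/r,\kappa r^\alpha)$-pair.

\subsection{The main estimate}
Let $\Theta_0$ be the small-energy threshold of Proposition \ref{prop:small}. The singular set at scale $r$ is
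\[
\Ss_r=\{x\in B_1:\ \Theta(x,t)\ge\Theta_0\text{ for all }t\in[r,1]\}.
\]

\begin{thm}\label{thm:main}
For every $\Lambda$ there are $\kappa_0,C>0$ such that the following holds for all $(\ell,\kappa)$-pairs with $\ell\le1$, $\kappa\le\kappa_0$ and $\int_{B_4}|\nabla u|^2\le\Lambda$, and for all $r\in[\ell,1]$.
\begin{enumerate}[label=\rm(\roman*)]
\item $\Theta(x,r)\le C$ for every $x\in B_2$.
\item The set $\Ss_r$ contains $\Sing(u)\cap B_1$ and is covered by $Cr^{3-n}$ balls of radius $r$.
\item Let $\kappa=0$ and $g(x)=\sup_{\ell\le t\le1}(\fint_{B_t(x)}|\nabla u|^2)^{1/2}$. Then $B_1\cap\{g>C/r\}\subset\Ss_r$, and $|B_1\cap\{g>t\}|\le Ct^{-3}$ for all $t>0$.
\end{enumerate}
\end{thm}

\begin{remark}[Scope]
The estimates are interior ones, and their constants come partly from compactness arguments. We do not know whether the logarithm in Theorem \ref{thm:ran}(a) is necessary. For $n=3$ and $\M=\St$, where tangent maps are classified \cite{BCL}, one can expect a softer count of the defects. In general, compactness alone loses a constant on each block of scales and does not reach the exponent $3$.
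\end{remark}

\section{Correctors, small energy and compactness}\label{sec:prelim}

\subsection{Results from the literature}
Besides the theorem of De Giorgi and Nash, we use the following facts.
\begin{enumerate}[label=(R\arabic*)]
\item \emph{Smooth coefficients} \cite{SU,NV}. If $a$ is smooth, a minimizer $v$ of $\E(\cdot\,;B_2)$ is a minimizing harmonic map for the metric $(\det a)^{1/(n-2)}a^{-1}$. It is smooth outside $\Sing(v)$, which has dimension at most $n-3$. It satisfies \eqref{eq:NV}, with $C$ depending on the energy and on bounds for $a$ and its derivatives. If the energy is small, then $\sup_{B_1}|\nabla v|^2\le C\int_{B_2}|\nabla v|^2$. For $a=\Id$,
\begin{equation}\label{eq:exact}
t\,\partial_t\theta_v(y,t)=-4t^{-n}\int\psi'\Big(\frac{|z-y|^2}{t^2}\Big)|\nabla v(z)(z-y)|^2dz\ge0,
\end{equation}
and $\Theta_v(y,\cdot)$ is nondecreasing as well.

\item \emph{Luckhaus' lemma} \cite{Lu}, \cite[Chapter 2]{Si}. (a) Let $\eta>0$, and let $z\in H^1(B_1;\M)$ have energy below a constant depending on $\eta$. Then there are $r\in(\frac34,1)$ and $w\in H^1(B_r;\M)$ with $w=z$ on $\partial B_r$ and
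\[
\int_{B_r}|\nabla w|^2\le\eta\int_{B_1}|\nabla z|^2+C_\eta\int_{B_1}|z-(z)_{B_1}|^2 .
\]
(b) Let $A=B_{(1+\eta)r}\setminus B_r$ with $1\le r\le4$ and $\eta$ small. Let $z_0,z_1\in H^1(A;\M)$ have energy at most $\Lambda$, with $\|z_0-z_1\|_{L^2(A)}$ small in terms of $\eta$ and $\Lambda$. Then some $w\in H^1(A;\M)$ has inner trace $z_0$, outer trace $z_1$, and
\[
\int_A|\nabla w|^2\le C\int_A\big(|\nabla z_0|^2+|\nabla z_1|^2+\eta^{-2}|z_0-z_1|^2\big),
\]
with $C$ independent of $\eta$.

\item \emph{Linear excess decay} \cite{GNO}. For a matrix $\xi$ with columns $\xi_i$ put $\xi^\sharp=\sum_i\xi_i\otimes(e_i+\nabla\phi_i)$, and let $X_h(t)^2=\min_\xi\fint_{B_t(x)}|\nabla h-\xi^\sharp|^2$. Suppose that \eqref{eq:H2} holds for the balls centered at $x\in B_1$. There is $K_0$ such that, for $K_0\ell\le t'\le t\le1$ and every $a$-harmonic $h$ in $B_t(x)$,
\[
X_h(t')\le C(t'/t)^{1/2}X_h(t),\qquad c|\xi|^2\le\fint_{B_t(x)}|\xi^\sharp|^2\le C|\xi|^2 .
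\]

\item \emph{The discrete Reifenberg theorem} \cite{NV}. Let $1\le k\le n$, let $B_{s_i}(x_i)\subset B_2$ be disjoint balls centered in $B_1$, and let $\nu=\sum_is_i^k\delta_{x_i}$. Put $D_\nu(y,s)=\inf_Vs^{-k-2}\int_{B_s(y)}\dist(\cdot,V)^2d\nu$, the infimum being over affine $k$-planes. There are $c_*,C_*>0$ depending only on $n$ such that $\nu(B_1)\le C_*$ provided that
\[
\int_{B_r(z)}\int_0^rD_\nu(y,s)\frac{ds}s\,d\nu(y)\le c_*r^k\quad\text{for all }B_r(z)\subset B_2 .
\]
\end{enumerate}

\subsection{Corrector estimates}
Part (ii) of the next lemma is a quantitative form of the recovery sequence of \cite{DDI}.

\begin{lemma}\label{lem:corr}
There is $\beta\in(0,\alpha]$ with the following property. Let $(a,u)$ be a $\delta$-pair with $\delta\le1$ and $(\phi,\sigma)_{B_4}=0$. Let $B\subset B_{7/2}$ be a ball, and let $G\in C^1_c(B;\R^{d\times n})$ have columns $G_i$.
\begin{enumerate}[label=\rm(\roman*)]
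\item For $z\in H^1(B;\R^d)$ and $0\le\zeta\in C^1(\R^n)$,
\[
\int_B\zeta\,a\nabla z:\nabla z\ge\int_B\zeta\,(2G:\nabla z-|G|^2)-C\delta^\beta\|\zeta\|_{C^1}\big(\|G\|_{C^1}^2+\|\nabla z\|_{L^2}^2\big).
\]
\item If $w\in H^1(B;\M)$ and $\delta^\beta\|G\|_\infty\le c$, then $\widehat w=\pi(w+\sum_i\phi_iG_i)$ lies in $H^1(B;\M)$, has the same trace as $w$, and
\[
\E(\widehat w;B)^{1/2}\le\big(1+C\delta^\beta\|G\|_\infty\big)\big(\|G\|_{L^2}+C\|\nabla w-G\|_{L^2(B)}+C\delta^{\beta/2}\|G\|_{C^1}\big).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
By (H2), $\|(\phi,\sigma)\|_{L^2(B_4)}\le C\delta^\alpha$. The functions $x_i+\phi_i$ are $a$-harmonic, so they are bounded in $H^1(B_{7/2})$ and in a H\"older space on $B_{7/2}$. Interpolation gives $\|\phi\|_{L^\infty(B_{7/2})}\le C\delta^\beta$.

For scalar $f\in C^1_c(B)$ and $h\in H^1(B)$, the skew-symmetry of $\sigma_i$ yields
\[
\Big|\int f\big(a(e_i+\nabla\phi_i)-e_i\big)\cdot\nabla h\Big|=\Big|\int\sigma_i\nabla f\cdot\nabla h\Big|\le C\delta^\beta\|\nabla f\|_\infty\|\nabla h\|_{L^2}.
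\]
Let $G^\sharp=\sum_iG_i\otimes(e_i+\nabla\phi_i)$. We apply this estimate to the components of $\zeta G_i$ and $z$. We also apply it to $f=\zeta G_i\cdot G_j$ and $h=x_j+\phi_j$, and then integrate $f\partial_i\phi_j$ by parts. This gives
\begin{align*}
\int\zeta\,aG^\sharp:\nabla z&=\int\zeta\,G:\nabla z+O\big(\delta^\beta\|\zeta\|_{C^1}\|G\|_{C^1}\|\nabla z\|_{L^2}\big),\\
\int\zeta\,aG^\sharp:G^\sharp&=\int\zeta|G|^2+O\big(\delta^\beta\|\zeta\|_{C^1}\|G\|_{C^1}^2\big).
\end{align*}
Expanding $\int_B\zeta\,a(\nabla z-G^\sharp):(\nabla z-G^\sharp)\ge0$ proves (i). For (ii), note that
\[
\nabla\Big(w+\sum_i\phi_iG_i\Big)=G^\sharp+(\nabla w-G)+\sum_i\phi_i\nabla G_i ,
\]
and use the second identity with $\zeta=1$, the triangle inequality and \eqref{eq:proj}.
\end{proof}

\subsection{Regions of small energy}
The next two statements are of the type found in \cite{Shi} and \cite{LY}. We include the proofs to cover almost minimizers and random coefficients.

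\begin{prop}\label{prop:small}
There are $\Theta_0>0$ and $\gamma\in(0,\frac14]$, depending only on $n,\M,\lambda,\alpha$, with the following property. Assume {\rm(H1)} and {\rm(H3)}, and let $B_r(x)\subset B_4$. If $\Theta(x,r)\le\Theta_0$ and $\kappa r^\alpha\le\Theta_0$, then $u$ is continuous near $x$ and $\operatorname{osc}_{B_t(x)}u\le C(t/r)^\gamma$ for $t\le r/4$.
\end{prop}

\begin{proof}
\step{Step 1: Harmonic replacement.}
We work on a ball rescaled to $B_1$ and put $E=\int_{B_1}|\nabla u|^2$. Let $h$ be $a$-harmonic with the trace of $u$, and let $T$ be obtained by truncating each component of $h-u$ at a small level $\tau$. Since $\int a\nabla h:\nabla T=0$, we have $\E(u+T)=\E(u)-\E(T)$. Comparing $u$ with $\pi(u+T)$ and using \eqref{eq:proj} gives
\begin{equation}\label{eq:repl}
\int_{B_1}|\nabla T|^2\le C(\tau E+\kappa).
\end{equation}
With $2^*=2n/(n-2)$, the Poincar\'e and Sobolev inequalities then yield
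\[
\int_{B_1}|u-h|^2\le\int_{B_1}|T|^2+\tau^{2-2^*}\int_{B_1}|u-h|^{2^*}\le CZ,\qquad Z:=\tau E+\kappa+\tau^{2-2^*}E^{2^*/2}.
\]
By the H\"older estimate for $h$, with some exponent $\gamma_0\le\frac12$,
\[
\fint_{B_t}|u-(u)_{B_t}|^2\le Ct^{2\gamma_0}E+Ct^{-n}Z .
\]

\step{Step 2: Decay.}
By (R2)(a) and (H3), whenever $\Theta(0,t)$ is small enough,
\[
\Theta(0,t/2)\le\tfrac14\Theta(0,t)+C\fint_{B_t}|u-(u)_{B_t}|^2+C\kappa .
\]
If $E$ is small in terms of $J$, we can iterate this $J$ times and find $\Theta(0,2^{-J})\le C4^{-J\gamma_0}E+C_JZ$. We choose first $J$, then $\tau$, and then a threshold $E_1$ for $E$. After scaling back, we obtain that $\Theta(y,t)\le E_1$ implies
\[
\Theta(y,2^{-J}t)\le\tfrac12\Theta(y,t)+C\kappa t^\alpha .
\]
If $\Theta_0$ is small, this can be iterated from $t=r/2$ at every $y\in B_{r/2}(x)$. Hence $\Theta(y,t)\le C(t/r)^{2\gamma}$, and Morrey's lemma concludes the proof.
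\end{proof}

\begin{prop}\label{prop:lip}
Let $(a,u)$ be an $(\ell,0)$-pair, let $x\in B_1$, and let $\Theta(x,r)\le\Theta_0$ for some $r\in[\ell,1]$. Then $\fint_{B_t(x)}|\nabla u|^2\le Cr^{-2}$ for all $t\in[\ell,r]$. The bound \eqref{eq:H2} is needed only for balls centered at $x$.
\end{prop}

\begin{proof}
Let $X=X_u$ be as in (R3), let $\xi(t)$ attain the minimum, and put $Y(t)^2=\fint_{B_t(x)}|\nabla u|^2$. Set $t_0=r/K$ with $K$ large. For $t\le t_0$ let $h$ be the $a$-harmonic replacement of $u$ in $B_t(x)$. By the maximum principle and Proposition \ref{prop:small}, $|u-h|\le C(t/r)^\gamma$. So we can use \eqref{eq:repl} with $\tau=C(t/r)^\gamma$ and $T=h-u$. Together with (R3), this gives for a fixed small $\varsigma$ and all $t\in[K_0\ell/\varsigma,t_0]$
\[
X(\varsigma t)\le\tfrac12X(t)+C(t/r)^{\gamma/2}Y(t),\qquad|\xi(\varsigma t)-\xi(t)|\le CX(t).
\]
Moreover $Y\le X+C|\xi|\le CY$. Summing over the radii $t_j=\varsigma^jt_0\ge K_0\ell$, we find
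\[
\max_jY(t_j)\le CY(t_0)+C\sum_jX(t_j)\le CY(t_0)+CK^{-\gamma/2}\max_jY(t_j).
\]
Fix $K$ so that the last term is absorbed. Then $Y(t_j)\le CY(r)\le C/r$. Every $t\in[\ell,r]$ is comparable to a larger radius among $r$ and the $t_j$, so the claim follows.
\end{proof}

\subsection{Compactness}

\begin{prop}\label{prop:cpt}
Let $(a_j,u_j)$ be $\delta_j$-pairs with $\delta_j\to0$ and $\int_{B_4}|\nabla u_j|^2\le\Lambda$. Along a subsequence, $u_j\rightharpoonup v$ in $H^1(B_4)$, where $v$ is a minimizing harmonic map in every ball compactly contained in $B_{7/2}$. Moreover $a_j\nabla u_j:\nabla u_j\,dx\overset*\rightharpoonup|\nabla v|^2dx$ in $B_{7/2}$.
\end{prop}

\begin{proof}
Let $v$ and $\mu$ be weak limits of the maps and of the energy measures. Lemma \ref{lem:corr}(i), with $G$ approximating $\nabla v$, shows that $\mu\ge|\nabla v|^2dx$ in $B_{7/2}$.

Fix $r\in(3,\frac72)$ with $\mu(\partial B_r)=0$. Let $w\in H^1(B_r;\M)$ have the trace of $v$, and let $G\in C^1_c(B_r)$. We use the map $\widehat w$ of Lemma \ref{lem:corr}(ii) in $B_r$, and join $v$ to $u_j$ in $A=B_{(1+\eta)r}\setminus B_r$ by (R2)(b). Then (H3) gives, as $j\to\infty$,
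\[
\mu(B_r)\le\big(\|G\|_{L^2}+C\|\nabla w-G\|_{L^2(B_r)}\big)^2+C\mu(\overline A)+C\int_A|\nabla v|^2 .
\]
Letting $\eta\to0$ and $G\to\nabla w$, we obtain $\mu(B_r)\le\int_{B_r}|\nabla w|^2$. The choice $w=v$ identifies $\mu$, and the general choice proves minimality.
\end{proof}

\begin{lemma}\label{lem:finite}
There is $C_0=C_0(n,\lambda)$ such that the following holds for every $\Lambda$.
\begin{enumerate}[label=\rm(\roman*)]
\item For each $K\ge1$ there is $\delta>0$ such that every $\delta$-pair with $\int_{B_4}|\nabla u|^2\le\Lambda$ satisfies $\Theta(x,t)\le C_0\Lambda+1$ for $|x|\le3$ and $1/K\le t\le1$.
\item There are $L\ge2$ and $\delta>0$ such that, for every $\delta$-pair with $\int_{B_4}|\nabla u|^2\le\Lambda$, each $1/L$-separated subset of $\{x\in B_1:\Theta(x,1/L)\ge\Theta_0\}$ has at most $L^{n-5/2}$ points.
\end{enumerate}
\end{lemma}

\begin{proof}
We argue by contradiction, using Proposition \ref{prop: cpt}. In (i) only radii $t\le\frac14$ matter, and for these the limit satisfies $\Theta_v(x,t)\le\Theta_v(x,\frac14)\le4^{n-2}\Lambda$. So $C_0=4^{n-2}/\lambda$ works.

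For (ii), the limit is bounded in $W^{1,p}(B_2)$ with $p=\frac{11}4$, by (R1). At each limit point $x$ we have $\Theta_v(x,1/L)\ge\lambda\Theta_0$, hence $\int_{B_{1/L}(x)}|\nabla v|^p\ge cL^{p-n}$. There can be at most $CL^{n-11/4}$ such separated points, with $C$ independent of $L$. It suffices to fix $L$ with $CL^{-1/4}<1$.
\end{proof}

\section{An almost-monotonicity formula}\label{sec:mono}

We first prove the formula under an energy bound at smaller scales, and then remove that assumption.

\subsection{Domain variations of the averaged minimizer}

\begin{prop}\label{prop:mono}
For every $M$ there are $c,C>0$ with the following property. Let $(a,u)$ be a $\delta$-pair, let $\rho\in(0,1]$, and assume that
\begin{equation}\label{eq:morrey}
\Theta(x,t)\le M\quad\text{for }x\in B_3,\ \rho\le t\le1 .
\end{equation}
Put $\omega=C(\rho+\delta)^c$. Then there is a matrix field $G$ with $\|G\|_{L^2(B_2)}\le C$ such that
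\begin{align}
\theta(y,1)-\theta(y,\tfrac12)+\omega&\ge c\int_{B_{1/4}}|G(z)(z-y)|^2dz&&\text{for all }y\in B_{1/8},\label{eq:mono}\\
\Big|\int(G-\nabla u):\Psi\Big|&\le\omega\|\Psi\|_{C^1}&&\text{for all }\Psi\in C^1_c(B_2;\R^{d\times n}).\label{eq:weak}
\end{align}
\end{prop}

\begin{proof}
We may assume that $\rho+\delta$ is small, since otherwise $G=0$ works for large $C$. Replacing $\rho$ by $\max\{\rho,\delta^{\beta/10}\}$, we may also assume that $\delta\le\delta^\beta\le\rho^{10}$. It then suffices to prove the claims with $\omega=C\rho^{\gamma/2}$.

\step{Step 1: The bad set carries little energy.}
Let
\[
S=\{x\in B_3:\Theta(x,t)\ge\Theta_0\text{ for all }t\in[\rho,1]\},
\]
and take $L$ from Lemma \ref{lem:finite}(ii) for the energy bound $4^{n-2}M$. If $x\in S$ and $L\rho\le t\le\frac14$, the rescaling at $(x,t)$ is a $\delta/\rho$-pair to which that lemma applies. Hence $S\cap B_t(x)$ is covered by $L^{n-5/2}$ balls of radius $t/L$ centered in $S$.

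Iterating from $t=\frac14$, we cover $S$ by $C\rho^{5/2-n}$ balls centered in $S$, with a common radius in $[\rho,L\rho)$. By \eqref{eq:morrey},
\begin{equation}\label{eq:bad}
\int_{B_{3\rho}(S)}|\nabla u|^2\le C\rho^{1/2}.
\end{equation}
Put $s=\rho^2$. By Proposition \ref{prop:small},
\begin{equation}\label{eq:osc}
\operatorname{osc}_{B_s(x)}u\le C\rho^\gamma\quad\text{for }x\in B_3\setminus S .
\end{equation}

\step{Step 2: Removing the microstructure.}
Choose $R\in(\frac52,\frac{11}4)$ with $\int_{B_R\setminus B_{R-4\rho}}|\nabla u|^2\le C\rho$. Let $\chi\in C^\infty_c(B_{R-\rho};[0,1])$ vanish on $B_\rho(S)$, equal $1$ on $B_{R-3\rho}\setminus B_{2\rho}(S)$, and satisfy $|\nabla\chi|\le C/\rho$. Let $\varrho_s$ be an even mollifier supported in $B_s$, and define
\[
u_s=\varrho_s*u,\qquad G=\chi\nabla u_s,\qquad\widetilde u=\pi\big(u+\chi(u_s-u)\big).
\]
By \eqref{eq:osc}, $\widetilde u\in H^1(B_R;\M)$ is well defined, and it equals $u$ near $\partial B_R$. Also $\|G\|_{L^2}\le C$ and $\|G\|_{C^1}\le C\rho^{-4}$. We claim that
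\begin{equation}\label{eq:close}
\|\nabla\widetilde u-G\|_{L^2(B_R)}\le C\rho^\gamma .
\end{equation}

On $B_R\cap\{\chi<1\}$ we use the pointwise bound
\[
|\nabla\widetilde u|+|G|\le C\big(|\nabla u|+\chi|\nabla u_s|+\rho^{-1}|u_s-u|\big).
\]
By \eqref{eq:bad}, the choice of $R$, and $\|u_s-u\|_{L^2(B_R)}\le Cs$, the right-hand side has $L^2$ norm at most $C\rho^{1/4}$ on this set. On $\{\chi=1\}$ we use that $\nabla u$ is tangent to $\M$, that is, $\nabla u=D\pi(u)\nabla u$. Thus
\[
\nabla\widetilde u(x)-G(x)=\int\varrho_s(x-y)\big(D\pi(u_s(x))-D\pi(u(y))\big)\nabla u(y)\,dy ,
\]
which is at most $C\rho^\gamma\varrho_s*|\nabla u|$ by \eqref{eq:osc}. This proves \eqref{eq:close}.

In the same way $\|G-\nabla u_s\|_{L^2(B_2)}\le C\rho^{1/4}$. Together with $\|u_s-u\|_{L^2(B_2)}\le Cs$, this gives \eqref{eq:weak}.

\step{Step 3: The lower bound.}
Let $0\le\zeta\in C^1(\R^n)$ and $G'=\varrho_s*G\in C^1_c(B_R)$. Moving the convolution across $\zeta$ costs $O(s\|\zeta\|_{C^1})$, and $G:\nabla u_s\ge|G|^2$. Using Jensen's inequality for the second estimate, we get
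\[
\int\zeta\,G':\nabla u\ge\int\zeta|G|^2-Cs\|\zeta\|_{C^1},\qquad\int\zeta|G'|^2\le\int\zeta|G|^2+Cs\|\zeta\|_{C^1}.
\]
Since $\delta^\beta\|G'\|_{C^1}^2\le C\rho^2$, Lemma \ref{lem:corr}(i) yields
\begin{equation}\label{eq:lower}
\int_{B_R}\zeta\,a\nabla u:\nabla u\ge\int\zeta|G|^2-C\rho\|\zeta\|_{C^1}.
\end{equation}

\step{Step 4: Deforming and restoring the microstructure.}
Let $Y\in C^2_c(B_2;\R^n)$ with $\|Y\|_{C^2}\le1$. For small $|t|$ put $\Phi_t=\mathrm{id}+tY$ and $G^t=(G\circ\Phi_t)D\Phi_t$. Then $\|G^t\|_{C^1}\le C\rho^{-4}$, and $\|\nabla(\widetilde u\circ\Phi_t)-G^t\|_{L^2(B_R)}\le C\rho^\gamma$ by \eqref{eq:close}. Lemma \ref{lem:corr}(ii), applied to $\widetilde u\circ\Phi_t$ and $G^t$, produces a competitor for $u$ in $B_R$. By (H3),
\begin{equation}\label{eq:upper}
\E(u;B_R)\le\int|G^t|^2+C\rho^\gamma .
\end{equation}
Combining the case $t=0$ with \eqref{eq:lower} for the weights $\|\zeta\|_\infty\pm\zeta$, we find
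\begin{equation}\label{eq:dens}
\Big|\int\zeta\,\big(a\nabla u:\nabla u-|G|^2\big)\Big|\le C\rho^\gamma\|\zeta\|_{C^1}\quad\text{for all }\zeta\in C^1_c(B_2).
\end{equation}

Next, \eqref{eq:lower} with $\zeta=1$ and \eqref{eq:upper} give $\int|G|^2\le\int|G^t|^2+C\rho^\gamma$. A change of variables shows that
\[
\int|G^t|^2=\int|G|^2-t\int\big(|G|^2\dv Y-2G^\intercal G:DY\big)+O(t^2).
\]
Taking $t=\pm\rho^{\gamma/2}$, we conclude that for all $Y\in C^2_c(B_2;\R^n)$
\begin{equation}\label{eq:stat}
\Big|\int|G|^2\dv Y-2G^\intercal G:DY\Big|\le C\rho^{\gamma/2}\|Y\|_{C^2}.
\end{equation}

\step{Step 5: Conclusion.}
For $y\in B_{1/8}$ and $t\in[\frac12,1]$ let $\theta_G(y,t)=t^{2-n}\int\psi(|z-y|^2/t^2)|G|^2dz$. Inserting $Y(z)=\psi(|z-y|^2/t^2)(z-y)$ in \eqref{eq:stat} gives
\[
t\,\partial_t\theta_G(y,t)=-4t^{-n}\int\psi'\Big(\frac{|z-y|^2}{t^2}\Big)|G(z)(z-y)|^2dz+O(\rho^{\gamma/2}).
\]
The weight $-\psi'$ is nonnegative, and it is bounded below for $z\in B_{1/4}$. We integrate in $t$ and replace $\theta_G$ by $\theta$ using \eqref{eq:dens}. This is \eqref{eq:mono}.
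\end{proof}

\subsection{Energy bounds at all large scales}

\begin{proof}[Proof of Theorem \ref{thm:main}\,{\rm(i)}]
Put $M_1=C_0\Lambda+1$. There is $\Lambda'\ge\Lambda$, depending only on $n,\lambda,\Lambda$, with the following property: if $\theta(x,r)\le M_1/\lambda+1$, then the rescaling at $(x,r/8)$ has energy at most $\Lambda'$ in $B_4$. Let $M=C_0\Lambda'+1$. We claim that, for suitable $K'$ and $\kappa_0$,
\begin{equation}\label{eq:claim}
\Theta(x,t)\le M\quad\text{whenever }K'\ell\le t\le1\text{ and }|x|\le2+t^{1/2}.
\end{equation}
This implies (i), at the cost of a factor $(K')^{n-2}$ for smaller radii. We will fix a large dyadic $K$ depending on $M$, and afterwards $K'$ and $\kappa_0$ depending on $K$.

Suppose that \eqref{eq:claim} fails. Choose a violating $(x,\rho)$ such that no radius $t\ge2\rho$ violates it. In particular $\ell\le1/K'$. If $K'$ is large and $\kappa_0$ is small, Lemma \ref{lem:finite}(i) gives $\Theta(y,t)\le M_1$ for $|y|\le3$ and $t\in[(4K)^{-2},1]$. Hence $\rho<(4K)^{-2}$ and $\theta(x,1/K)\le M_1/\lambda$.

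Let $r\in[K\rho,1/K]$ be dyadic. If $y\in B_{3r}(x)$ and $\max\{4\rho,36r^2\}\le t\le r$, then
\[
|y|\le2+\rho^{1/2}+3r\le2+t^{1/2},
\]
so that $\Theta(y,t)\le M$. The rescaling at $(x,r)$ therefore satisfies \eqref{eq:morrey} down to the radius $\max\{4\rho/r,36r\}$. It is also a $(\rho/r+r^\alpha)$-pair. By \eqref{eq:mono},
\[
\theta(x,r/2)\le\theta(x,r)+C(\rho/r+r^\alpha)^c .
\]
The errors add up to at most $CK^{-c\alpha}$, and we fix $K$ so that this is at most $1$.

For the dyadic $r_*\in[K\rho,2K\rho)$ we obtain $\theta(x,r_*)\le M_1/\lambda+1$. So the rescaling at $(x,r_*/8)$ has energy at most $\Lambda'$, and it is a $\max\{8/K',\kappa_0\}$-pair. For $K'$ large and $\kappa_0$ small, Lemma \ref{lem:finite}(i) applies to it at the radius $8\rho/r_*\in(4/K,8/K]$. It gives $\Theta(x,\rho)\le M$, a contradiction.
\end{proof}

\section{Proof of the main estimate}\label{sec:proof}

Throughout this section $(a,u)$ is as in Theorem \ref{thm:main}, with $\kappa_0\le\min\{\Theta_0,1\}$. We put $k=n-3$, fix $r_0\in[\ell,1]$, and write $S=\Ss_{r_0}$.

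By part (i), Proposition \ref{prop:mono} applies to the rescaling at $(x,r)$ for every $x\in B_1$ and every dyadic $r\in[\ell,\frac14]$. Its error is at most $\omega(r):=C(\ell/r+r^\alpha)^c$. Let $G_{x,r}$ be the resulting field, scaled back like a gradient. For $y\in B_1$ and dyadic $r\in[\ell,\frac14]$ define
\[
\vartheta(y,r)=\theta(y,r)+\sum_{t\text{ dyadic},\ \ell\le t\le r}\omega(t),\qquad W(y,r)=\vartheta(y,r)-\vartheta(y,r/2),
\]
the latter for $r\ge2\ell$. Since the errors are summable, $0\le\vartheta\le E_0$ for a constant $E_0$. By \eqref{eq:mono},
\begin{equation}\label{eq:W}
W(y,r)\ge c\,r^{-n}\int_{B_{r/4}(x)}|G_{x,r}(z)(z-y)|^2dz\quad\text{for }y\in B_{r/8}(x)\cap B_1 .
\end{equation}
In particular, $\vartheta(y,\cdot)$ is nondecreasing.

We will twice use the following consequence of Proposition \ref{prop:cpt}. Take a sequence of such pairs, with points $x\in S$ and radii $r$ such that $r\to0$ and $r/r_0\to\infty$. Then $\omega(r)\to0$, and a subsequence of the rescalings at $(x,r)$ converges to a minimizing harmonic map $v$. Since $\Theta_v(0,t)\ge\lambda\Theta_0$ for all small $t$, we have $0\in\Sing(v)$. We call $v$ a \emph{singular limit}.

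\subsection{Flatness and packing}

\begin{lemma}\label{lem:flat}
There are $K_1,C$ with the following property. Let $x\in S$, let $r\in[K_1r_0,1/K_1]$ be dyadic, and let $\nu$ be a finite measure on $B_{r/8}(x)\cap B_1$. Then
\[
\inf_V\int\dist(y,V)^2d\nu(y)\le Cr^2\int W(y,r)\,d\nu(y),
\]
where $V$ ranges over affine $k$-planes.
\end{lemma}

\begin{proof}
Write $G=G_{x,r}$. For suitable $K_1$ and $c$, all orthonormal vectors $\xi_1,\dots,\xi_{k+1}$ satisfy
\begin{equation}\label{eq:nondeg}
r^{2-n}\int_{B_{r/4}(x)}\sum_{i\le k+1}|G\xi_i|^2\ge c .
\end{equation}
Indeed, otherwise we obtain a singular limit $v$, and the rescaled fields $G$ converge weakly to $\nabla v$ by \eqref{eq:weak}. Then $v$ is invariant in $n-2$ directions in $B_{1/4}$. So $\Sing(v)$ contains an $(n-2)$-dimensional disc, contrary to (R1).

Let $\bar y$ be the barycenter of $\nu$. Let $\lambda_1\ge\dots\ge\lambda_n$ be the eigenvalues of $\int(y-\bar y)\otimes(y-\bar y)\,d\nu$, with orthonormal eigenvectors $\xi_i$. For every $z$,
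\[
\lambda_iG(z)\xi_i=\int\big((y-\bar y)\cdot\xi_i\big)\,G(z)(y-z)\,d\nu(y).
\]
By the Cauchy--Schwarz inequality, $\lambda_i|G(z)\xi_i|^2\le\int|G(z)(y-z)|^2d\nu(y)$. We integrate over $B_{r/4}(x)$, sum over $i\le k+1$, and use \eqref{eq:nondeg} and \eqref{eq:W}. This gives $\lambda_{k+1}\le Cr^2\int W(y,r)\,d\nu$. The infimum in the statement equals $\lambda_{k+1}+\dots+\lambda_n$.
\end{proof}

\begin{lemma}\label{lem:pack}
There is $\eta>0$ with the following property. Let $R$ be dyadic with $32R\le1/K_1$. Let $B_{s_i}(x_i)$ be disjoint balls with dyadic radii $s_i\in[K_1r_0,R]$, whose centers belong to $S$ and lie in a ball of radius $R$. If $\vartheta(x_i,32R)-\vartheta(x_i,s_i)\le\eta$ for all $i$, then $\sum_is_i^k\le C(n)R^k$.
\end{lemma}

\begin{proof}
Let $k=0$, and suppose that two centers are at distance $s>0$. Apply Lemma \ref{lem:flat} to the sum of their Dirac masses, with dyadic $r\in(8s,16s]$. It gives $s^2\le C\eta s^2$, which is false for small $\eta$. So there is at most one ball.

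Let $k\ge1$ and $\mu_t=\sum_{s_i\le t}s_i^k\delta_{x_i}$. We prove by induction over dyadic $t\le R$ that $\mu_t(B_t(x))\le C_*t^k$ for all $x$. For small $t$ the measure vanishes. Assume the bound for all dyadic radii below $t$. A ball contains only boundedly many centers of disjoint balls of comparable radius, so a covering argument gives
\begin{equation}\label{eq:rough}
\mu_{\min\{s,t\}}(B_{2s}(z))\le C(n)s^k\quad\text{for all }z\text{ and }s\le2t .
\end{equation}

Let $\nu$ be the restriction of $\mu_t$ to $B_t(x)$, and write $s_y$ for the radius attached to a center $y$. If $B_s(y)$ contains no other center, then $D_\nu(y,s)=0$. Otherwise, by disjointness, all centers in $B_s(y)$ have radii below $s$. Let $\hat s$ be the dyadic number in $[8s,16s)$. For $s\le2t$, Lemma \ref{lem:flat} yields
\[
D_\nu(y,s)\le Cs^{-k}\mathbf 1_{\{s_y<s\}}\int_{B_s(y)}\mathbf 1_{\{s_{y'}<s\}}W(y',\hat s)\,d\nu(y').
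\]
For $B_r(z)\subset B_{2t}(x)$, we apply Fubini's theorem and use \eqref{eq:rough} twice:
\[
\int_{B_r(z)}\int_0^rD_\nu(y,s)\frac{ds}s\,d\nu(y)\le C\int_{B_{2r}(z)}\mathbf 1_{\{s_{y'}<r\}}\int_{s_{y'}}^rW(y',\hat s)\frac{ds}s\,d\nu(y')\le C\eta r^k .
\]
Here the inner integral is bounded by a telescoping sum, and hence by $\eta$. For small $\eta$, (R4) completes the induction.
\end{proof}

\begin{lemma}\label{lem:span}
Given $\eta>0$ and a dyadic $q\le\frac12$, there are $\eta'>0$ and $K_2$ with the following property. Let $x\in S$, let $s\in[K_2r_0,1/K_2]$ be dyadic, and let $E\in\R$. Suppose that $y_0,\dots,y_k\in S\cap B_s(x)$ satisfy
\[
E-\eta'\le\vartheta(y_i,32qs)\le\vartheta(y_i,32s)\le E,
\]
and that each $y_i$ with $i\ge1$ has distance at least $qs$ from the affine span of $y_0,\dots,y_{i-1}$. Then $\vartheta(x,qs/8)\ge E-\eta$.
\end{lemma}

\begin{proof}
Otherwise we let $\eta'\to0$ and $K_2\to\infty$, and rescale at $(x,32s)$. We obtain a singular limit $v$ and points $y_i\in\overline B_{1/32}$ spanning a $k$-plane $V$. The terms $\omega(t)$ at the scales involved tend to zero, so
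\[
\theta_v(y_i,1)=\theta_v(y_i,q),\qquad\theta_v(0,q/256)\le\theta_v(y_0,q)-\eta .
\]
By \eqref{eq:exact}, $v$ is homogeneous of degree zero about $y_i$ in $B_1(y_i)$. Hence $v$ is invariant along $V$ in $B_{1/2}$.

If $0\notin V$, translations along $V$ and dilations about $y_0$ move the singular point $0$ through a set of dimension $k+1$, contrary to (R1). So $0\in V$. Then $\theta_v(0,q/256)=\theta_v(y_0,q/256)=\theta_v(y_0,q)$, a contradiction.
\end{proof}

\subsection{The covering argument}

\begin{proof}[Proof of Theorem \ref{thm:main}\,{\rm(ii)}]
The inclusion $\Sing(u)\cap B_1\subset S$ follows from Proposition \ref{prop:small}.

\step{Step 1: Choice of parameters.}
Let $q=q(n)$ be a small dyadic number, fixed in Step 3. Take $\eta$ from Lemma \ref{lem:pack}, and $\eta',K_2$ from Lemma \ref{lem:span}. Put $K=32\max\{K_1,K_2\}$, and let $r_1$ be the dyadic number in $[Kr_0,2Kr_0)$. If $r_1>1/K$ there is nothing to prove.

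Call a radius \emph{admissible} if it has the form $r_1q^{-j}\le1/K$ with an integer $j\ge0$. Let $\Nc(E)$ be the least number with the following property. Whenever $R$ is admissible, $S'\subset S$ lies in a ball of radius $R$, and $\vartheta(\cdot,32R)\le E$ on $S'$, the set $S'$ can be covered by at most $\Nc(E)(R/r_1)^k$ balls of radius $r_1$. This number is finite, and it vanishes for $E<0$.

\step{Step 2: Stopping radii.}
Fix such $R$ and $S'$. For $x\in S'$ and admissible $s\in(r_1,R]$ let
\[
F(x,s)=\{y\in S'\cap B_s(x):\vartheta(y,32qs)>E-\eta'\}.
\]
Call $(x,s)$ \emph{thin} if $F(x,s)$ lies within distance $qs$ of an affine $(k-1)$-plane. For $k=0$ this means $F(x,s)=\emptyset$. Let $s(x)$ be the largest $s$ for which $(x,s)$ is thin, and let $s(x)=r_1$ if there is none.

By Vitali's lemma there are $x_i\in S'$ such that, with $s_i=s(x_i)$, the balls $B_{s_i/8}(x_i)$ are disjoint and the balls $B_{s_i}(x_i)$ cover $S'$. At most $9^n$ of them have $s_i=R$. If $s_i<R$, then $(x_i,s_i/q)$ is not thin. So we can select points $y_0,\dots,y_k\in F(x_i,s_i/q)$ one after another as in Lemma \ref{lem:span}, and we obtain $\vartheta(x_i,s_i/8)\ge E-\eta$. Lemma \ref{lem:pack} now gives
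\[
\sum_is_i^k\le C_1R^k,\qquad C_1=C_1(n).
\]

\step{Step 3: Recursion.}
If $s_i>r_1$, then $(x_i,s_i)$ is thin. Thus $F(x_i,s_i)$ is covered by $C_2q^{1-k}$ balls of radius $qs_i$, with $C_2=C_2(n)$, and $\vartheta(\cdot,32qs_i)\le E$ on it. The rest of $S'\cap B_{s_i}(x_i)$ is covered by $C_2q^{-n}$ balls of radius $qs_i$, and there $\vartheta(\cdot,32qs_i)\le E-\eta'$. Summing over $i$, we obtain
\[
\Nc(E)\le C_1\big(1+C_2q\,\Nc(E)+C_2q^{k-n}\Nc(E-\eta')\big).
\]
Fix $q$ with $C_1C_2q\le\frac12$. Then $\Nc(E)\le C+C\Nc(E-\eta')$, and so $\Nc(E_0)\le C$.

Finally, we cover $B_1$ by boundedly many balls of the largest admissible radius. It follows that $S$ is covered by $Cr_1^{-k}$ balls of radius $r_1$, and hence by $Cr_0^{3-n}$ balls of radius $r_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}\,{\rm(iii)}]
If $x\in B_1\setminus\Ss_r$, then $\Theta(x,r')<\Theta_0$ for some $r'\in[r,1]$. We use Proposition \ref{prop:lip} for radii below $r'$ and part (i) for radii above $r'$. This gives $g(x)\le C/r$. By (ii), $|B_1\cap\{g>C/r\}|\le Cr^3$ for $r\in[\ell,1]$. Since $g\le C/\ell$ by (i), the bound for all $t$ follows.
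\end{proof}

\section{Application to periodic and random composites}\label{sec:appl}

Let $a$ be symmetric and uniformly elliptic on $\R^n$, and either periodic or stationary ergodic. Then there are an effective matrix $\bar a$ and correctors $(\phi,\sigma)$ with $a(e_i+\nabla\phi_i)=\bar ae_i+\dv\sigma_i$; see \cite{JKO,GNO}. After a linear change of variables, $\bar a=\Id$. On any fixed bounded set, the correctors $\e(\phi,\sigma)(\cdot/\e)$ of $a(\cdot/\e)$ satisfy \eqref{eq:H2} with $\alpha=1$ and $\ell=\ell_\e\ge\e$, as follows.
\begin{enumerate}[label=(M\arabic*)]
\item If $a$ is periodic, the correctors are periodic, and $\ell_\e=C\e$.
\item If $a$ has finite range of dependence and $n\ge3$, the correctors can be chosen stationary, and $\int_{B_1}|(\phi,\sigma)|^2$ has a finite stretched exponential moment \cite{GO}. A union bound and the Borel--Cantelli lemma then give $\ell_\e=\e|\log\e|^P$, almost surely for all small $\e$.
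\item If $a$ is only stationary and ergodic, the $L^2$ oscillation of the rescaled correctors tends to zero almost surely \cite{GNO}. So \eqref{eq:H2} holds with some random $\ell_\e\to0$.
\end{enumerate}
By a covering argument, in Theorems \ref{thm:per} and \ref{thm:ran} we may assume that $\bar a=\Id$ and that $u=u_\e$ is minimizing in $B_4$. It is enough to prove the estimates in $B_{1/2}$.

We also recall the universal energy bound for simply connected targets.

\begin{lemma}[\cite{HL,HKL}]\label{lem:univ}
Let $\M$ be simply connected. Suppose that
\[
\int_{B_r(x)}|\nabla u|^2\le Q\Big(\int_{B_r(x)}|\nabla w|^2+r^{n-2}\Big)
\]
for all $r\le2R$ and all $w\in H^1(B_r(x);\M)$ with the trace of $u$. Then $\Theta(x,R)\le C(n,\M,Q)$.
\end{lemma}

\begin{proof}
Put $e(r)=\int_{B_r(x)}|\nabla u|^2$. The extension theorem of \cite{HL,HKL} provides, for almost every $r$, a competitor with energy at most $C\|\nabla u\|_{L^2(\partial B_r(x))}\|u\|_{L^2(\partial B_r(x))}$. Hence $e(r)\le Cr^{(n-1)/2}e'(r)^{1/2}+Qr^{n-2}$. If $e(R)\ge2Q(2R)^{n-2}$, then $e^2\le CR^{n-1}e'$ on $(R,2R)$. Integration gives $e(R)\le CR^{n-2}$.
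\end{proof}

\subsection{Periodic media}

\begin{proof}[Proof of Theorem \ref{thm:per}]
For $\e$ bounded away from zero the claim is (R1). So let $\e$ be small, and apply Theorem \ref{thm:main} with $\ell=C\e$ and $\kappa=0$. On balls of radius comparable to $\e$, the rescaled coefficients have bounded derivatives, and the rescaled energy is bounded by part (i). Thus (R1) applies on these balls with uniform constants.

If $g(x)\le c/\e$ with $c$ small, the small-energy estimate in (R1) shows that $x$ is regular and $|\nabla u(x)|\le Cg(x)$. By parts (ii) and (iii), the remaining set $B_1\cap\{g>c/\e\}$ is covered by $C\e^{3-n}$ balls of radius $\e$. In each of them, (R1) bounds the measure of $\{|\nabla u|>1/r\}$ by $C\e^{n-3}r^3$. Summing over these balls and using (iii) outside them, we obtain the second estimate in \eqref{eq:NV}.

For $r\le\e$, the same summation gives the first estimate. For $r\ge\e$ it follows from (ii).
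\end{proof}

\subsection{Random media}

\begin{proof}[Proof of Theorem \ref{thm:ran}]
Part (a) is Theorem \ref{thm:main}(ii) together with (M2).

For (b), let $2\le p<3$ and $f(x)=(\fint_{B_\e(x)}|\nabla u|^2)^{1/2}$. By Lemma \ref{lem:univ}, $f\le C/\e$. We apply (R1) in $B_\e(x)$, using its small-energy part if $\e f(x)$ is small and \eqref{eq:NV} otherwise. In both cases $\fint_{B_{\e/2}(x)}|\nabla u|^p\le Cf(x)^p$. So it suffices to bound $\int_{B_1}f^p$. The set $\Ss_{\ell_\e}$ contributes at most $C\ell_\e^3\e^{-p}$, which tends to zero.

Define the stationary field
\[
\mathcal C(z)=1+\sup_{t\ge1}\Big(\fint_{B_t(z)}|(\phi,\sigma)|^2\Big)^{1/2}.
\]
All its moments are finite, by (M2) and the maximal ergodic theorem. For balls centered at $x$, the bound \eqref{eq:H2} holds with the length $\ell_x=\e\,\mathcal C(x/\e)$.

Let $x\in B_1\setminus\Ss_r$ with $r\in[\ell_\e,1]$. If $\ell_x\le r$, Proposition \ref{prop:lip} at the radius $\ell_x$ gives
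\[
f(x)\le C\,\mathcal C(x/\e)^{n/2}/r .
\]
If $\ell_x>r$, the same bound follows from $f\le C/\e$. By Theorem \ref{thm:main}(ii), the function $f\,\mathcal C(\cdot/\e)^{-n/2}$ is therefore bounded in weak $L^3(B_1\setminus\Ss_{\ell_\e})$. By Birkhoff's theorem, $\int_{B_1}\mathcal C(x/\e)^jdx$ converges almost surely to a deterministic limit for every $j\in\mathbb N$. H\"older's inequality completes the proof.
\end{proof}

\subsection{Bloch points in chiral ferromagnets}
Let $D\subset\R^3$ be bounded and open. For $m\in H^1(D;\St)$ consider the energy studied in \cite{DDI},
\begin{align*}
\mathcal F_\e(m)={}&\frac12\int_Da\Big(\frac x\e\Big)|\nabla m|^2+\int_Db_\e\operatorname{curl}m\cdot m-\frac{\mu_0}2\int_Dh_d[M_\e m\mathbf 1_D]\cdot M_\e m\\
&+\int_D\varphi_\e(x,m)-\mu_0\int_Dh_a\cdot M_\e m .
\end{align*}
Here $a$ is scalar and falls under one of (M1)--(M3). The Dzyaloshinskii--Moriya coefficient $b_\e$, the saturation $M_\e$ and the anisotropy $\varphi_\e$ are bounded uniformly in $\e$. The applied field $h_a$ lies in $L^2$, and the stray field operator $h_d$ is bounded on $L^2(\R^3;\R^3)$.

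\begin{thm}\label{thm:bloch}
Let $m_\e$ minimize $\mathcal F_\e$ under perturbations compactly supported in $D$, and let $D'\Subset D$. There is $C$, independent of $\e$ and $m_\e$, such that for all small $\e$ the set $\Sing(m_\e)\cap D'$ is covered by $C$ balls of radius $\ell_\e$. In the random cases this holds almost surely.

If moreover $a$ is bounded in $C^{0,1/2}(\R^3)$ by a deterministic constant, then $m_\e$ has at most $C(\ell_\e/\e)^3$ singular points in $D'$. For periodic $a$ their number is thus bounded independently of $\e$.
\end{thm}

\begin{proof}
Write $m=m_\e$. Let $B\Subset D$ be a ball of radius $r\le1$, and let $w$ be a competitor in $B$ with $\E(w;B)\le\E(m;B)$. Since $\|m-w\|_{L^2}\le Cr^{3/2}$, minimality gives
\[
\E(m;B)\le\E(w;B)+Cr^{3/2}\big(1+\E(m;B)^{1/2}\big).
\]
For all other competitors this inequality is trivial. By Young's inequality and Lemma \ref{lem:univ}, $\Theta(x,r)\le C$ whenever $B_{2r}(x)\Subset D$. Hence (H3) holds near $D'$ with $\alpha=\frac12$ and $\kappa=C$, also after the linear change of variables that makes $\bar a=\Id$. Rescaling at a small fixed radius makes $\kappa\le\kappa_0$ and keeps the energy bound. The first claim follows from Theorem \ref{thm:main}(ii) with $n=3$.

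Now let $a\in C^{0,1/2}$. We freeze the coefficient at the center of a ball $B$ of radius $r\le\e$ and use $\Theta\le C$. For every competitor $w$ this gives
\[
\int_B|\nabla m|^2\le\int_B|\nabla w|^2+C(r/\e)^{1/2}r .
\]
So the rescaling of $m$ at $(x,c\e)$, with $c$ small, forms an $(\ell,\kappa_0)$-pair with the coefficient $\Id$, for every $\ell>0$. By Theorem \ref{thm:main}(ii), $\Sing(m)\cap B_{c\e}(x)$ is covered by $C$ balls of arbitrarily small radius, and therefore has at most $C$ points. Each ball of radius $\ell_\e$ is covered by $C(\ell_\e/\e)^3$ balls of radius $c\e$.
\end{proof}

\end{document}
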